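\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\par\medskip}

\newcommand{\Ad}{\mathbb A}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hnr}{{\mathbb H}^n_\RR}
\newcommand{\OOO}{\mathscr O}
\newcommand{\Z}{\mathscr Z}
\newcommand{\C}{\mathscr C}
\newcommand{\p}{\mathfrak p}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\bs}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
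\newcommand{\tr}{\operatorname{tr}}
\newcommand{\n}{\operatorname{n}}

\title{On the orbits and geodesic cycles\\ of noncongruence hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an arithmetic lattice $\Ga$ of simplest type in $\Spin(n,1)$ with
$n\geq 5$, congruence or not, we prove that two rational spacelike vectors
which are $\Ga$-equivalent modulo every integer are $\Ga$-equivalent, outside
the multiples of finitely many orbits. This local-global principle extends to
$r$-tuples of vectors when $n\geq 2r+3$, and to the commutator subgroup of
$\Ga$. It classifies the indefinite binary Hamiltonian forms of large
discriminant under any finite index subgroup of a Hamilton-Bianchi group. We
deduce that the Hodge type theorem of Bergeron, Millson and Moeglin is false
for noncongruence hyperbolic manifolds, in every dimension $n\geq 5$ and every
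positive degree in its range.
\end{abstract}

\section{Introduction}
\label{sect:intro}

By the work of Eichler \cite{Eic} and Kneser (see \cite{Kne2}), classifying
vectors under the integral spin group of an indefinite quadratic form in enough
variables is a local problem. The proof, by strong approximation, applies to
every congruence subgroup and gives no information on the other subgroups of
finite index. In signature $(n,1)$ these abound, since the lattices virtually
surject onto $\ZZ$ \cite{Mil} and onto nonabelian free groups \cite{Lub}.

The case $n=5$ includes the binary Hamiltonian forms. Parkkonen and Paulin
\cite{PP} gave their reduction theory, which shows that there are finitely
many classes with a given discriminant, and counted the representations of
integers by an indefinite form, relative to an arbitrary finite index subgroup.
Neither the classes under such a subgroup, nor the index of its groups of
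automorphs, which enters their counting formula, are determined by these
results.

In this paper, we show that the classification remains local without any
congruence hypothesis, up to a finite set of exceptions, and we apply this to
the homology of hyperbolic manifolds.

\medskip
Let $\OOO$ be an order in a definite quaternion algebra $A$ over $\QQ$, with
reduced norm $\n$ and reduced trace $\tr$. An {\it integral binary Hamiltonian
form} is a map
$$
f(u,v)=a\,\n(u)+\tr(\ov u\,b\,v)+c\,\n(v)
$$
with $a,c\in\ZZ$ and $b\in\OOO$. It is indefinite if its discriminant
$\Delta(f)=\n(b)-ac$ is positive, and {\it primitive} if $f/m$ is integral for
no integer $m>1$. Given a subgroup $\Ga$ of $\SL_2(\OOO)$, two forms $f,f'$ are
{\it $\Ga$-equivalent modulo $m$} if $(f'-f\circ\ga)/m$ is integral for some
$\ga\in\Ga$.

\begin{theo}\label{theo:ham}
Let $\Ga$ be a finite index subgroup of $\SL_2(\OOO)$. There exists
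$\Delta_0>0$ such that two primitive forms of discriminant at least $\Delta_0$
are $\Ga$-equivalent if and only if they are $\Ga$-equivalent modulo every
positive integer. The number of $\Ga$-classes of primitive forms of
discriminant $\Delta$ is a periodic function of $\Delta\geq\Delta_0$.
\end{theo}

Here is the general setting. Let $k$ be a totally real number field, with ring
of finite ad\`eles $\Af$. Let $(V,q)$ be a quadratic space over $k$, of
signature $(n,1)$ at one real place and positive definite at the others, and
let $G=\Spin(V)$. The arithmetic subgroups $\Ga$ of $G(k)$ act on the real
hyperbolic space $\hnr$, and they give all the lattices {\it of simplest type}
up to commensurability.

A subspace of $V$ is {\it positive} if $q$ is positive definite on it at every
real place. An {\it $r$-frame} is a basis $x=(x_1,\dots,x_r)$ of a positive
subspace, which we always denote by $X$. A {\it positive vector} is a
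$1$-frame. A property holds for {\it almost every} $r$-frame if there is a
finite set $Y$ of positive vectors such that it holds whenever
$X\cap\Ga Y=\emptyset$. This does not depend on the arithmetic group $\Ga$.
When $r=1$, it excludes finitely many $\Ga$-orbits of lines.

For a subgroup $N$ of $\Ga$, let $\ov N$ be its closure in $G(\Af)$. Then
$V^r\cap\ov N x$ is the set of frames which are $N$-equivalent to $x$ modulo
every positive integer.

\begin{theo}\label{theo:main}
Assume that $r\geq 1$ and $n\geq 2r+3$. Let $\Ga$ be an arithmetic subgroup of
$G(k)$, and let $N$ be any group with $[\Ga,\Ga]\subset N\subset\Ga$. Then for
almost every $r$-frame $x$, we have
$$
Nx=V^r\cap \ov N x\;.
$$
\end{theo}

The main case is $N=\Ga$, but $N$ may have infinite index. The second
assertion of the following consequence is a geometric criterion for being a
congruence subgroup.

\begin{coro}\label{coro:covers}
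Assume that $n\geq 5$, and let $\Ga'\subset\Ga$ be arithmetic subgroups of
$G(k)$.

(1) If $\ov{\Ga'}=\ov\Ga$, then all but finitely many of the finite volume
totally geodesic hypersurfaces of $\Ga\bs\hnr$ have a connected pull-back to
$\Ga'\bs\hnr$.

(2) If $\Ga$ is a congruence subgroup, and if $\Ga'$ contains the stabilizers
in $\Ga$ of positive vectors spanning infinitely many $\Ga$-inequivalent lines,
then $\Ga'$ is a congruence subgroup.
\end{coro}

The proof of Theorem \ref{theo:main} has two parts. We first show that almost
every totally geodesic submanifold of codimension $r$ contains closed geodesics
from a fixed finite list, given by products of two rational reflections. This
amounts to representing quadratic forms by definite ones, which we do by the
method of Ellenberg and Venkatesh \cite{EV}, using a theorem of Gorodnik and Oh
\cite{GO}. We then prescribe the images of these closed geodesics in a
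noncongruence quotient, by studying the action of one reflection on the
congruence kernel. The idea of controlling such an action by the congruence
subgroup property of an $S$-arithmetic group goes back to Serre's letter on
Hecke operators in \cite{Tho}, see also \cite{Ber}.

The closest earlier result that we know of is due to Rajan and Venkataramana
\cite{RV}. They show, for suitable subgroups $H$ of a semisimple group, that
the conjugates of the congruence kernel of $H$ together generate a finite index
subgroup of the ambient congruence kernel. Theorem \ref{theo:main} requires a
single stabilizer to surject onto a given finite quotient.

\medskip
Our last result concerns closed hyperbolic $n$-manifolds $M$ of simplest type.
Bergeron, Millson and Moeglin \cite{BMM} proved that if $M$ is a congruence
manifold and $r<n/3$, then $H_{n-r}(M,\QQ)$ is spanned by the classes of the
closed totally geodesic submanifolds. This analog of the Hodge conjecture has a
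purely geometric conclusion, and one may ask whether the congruence hypothesis
only serves the automorphic proof. It turns out to be necessary.

\begin{theo}\label{theo:hodge}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, and
let $r\geq 1$ with $n\geq 2r+3$. There exist a finite cover $M_1$ of $M$ and a
surjective morphism $\pi_1M_1\to\ZZ$, whose associated cyclic covers
$M_m\to M_1$ of degree $m$ have the following properties.

(1) For every $m$, every closed totally geodesic submanifold of codimension $r$
of $M_1$ has a connected pull-back to $M_m$.

(2) The dimension of $H_{n-r}(M_m,\QQ)$ is at least $m-O(1)$, whereas the
subspace spanned by the closed totally geodesic submanifolds has bounded
dimension.
\end{theo}

When $n\geq 5$, every integer $r<n/3$ satisfies $n\geq 2r+3$. Our proofs do not
give effective bounds on the exceptional sets, and they do not apply when
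$n=3$ or $n=4$.

Section \ref{sect:back} fixes the notation and collects the facts on quadratic
forms that we need. The two parts of the proof occupy Sections
\ref{sect:periods} and \ref{sect:kernel}. They are combined in Section
\ref{sect:class}, and Theorem \ref{theo:hodge} is proved in Section
\ref{sect:cycles}.

\section{Background on spin groups}
\label{sect:back}

We refer to \cite{OMe,Kne2,PlR} for this section. From now on, $n\geq 2r+3$.
We denote by $\langle\cdot,\cdot\rangle$ the symmetric bilinear form with
$\langle x,x\rangle=q(x)$, by $\Ad$ the ring of ad\`eles of $k$, and by $\p$ a
finite place of $k$. For a nondegenerate subspace $U\neq 0$ of $V$, we identify
$\Spin(U)$ with the subgroup of $G$ which fixes $U^\perp$ pointwise. Thus the
stabilizer of an $r$-frame $x$ is $\Spin(X^\perp)$, and we denote its
intersection with a group $\Ga$ by $\Ga_x$ or $\Ga_X$. By strong approximation,
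the $k$-points of $G$ and of $\Spin(X^\perp)$ are dense in their $\Af$-points.
In particular, $\ov\Ga$ is compact and open if $\Ga$ is arithmetic.

A positive subspace $X$ of dimension $r$ defines a totally geodesic subspace
$\C(X)$ of codimension $r$ in $\hnr$, made of the negative lines orthogonal to
$X$, on which $\Ga_X$ acts with finite covolume. Conversely, if a totally
geodesic subspace of codimension $r$ has a stabilizer of finite covolume, then
this stabilizer is absolutely irreducible on the corresponding linear subspace,
by Borel's density theorem. As its dimension exceeds $\frac{n+1}{2}$, this
linear subspace meets, hence equals, each of its conjugates under
$\operatorname{Aut}(\CC/k)$. It is therefore defined over $k$. So the (immersed)
{\it totally geodesic submanifolds} of finite volume and codimension $r$ in
$\Ga\bs\hnr$ are the quotients of the subspaces $\C(X)$ by their full
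stabilizers. If $\Ga$ is neat, the stabilizer of $\C(X)$ is $\Ga_X$, since it
acts on $X$ through a finite group.

A sequence $(x_j)$ of $r$-frames, with spans $X_j$, is {\it generic} if for
every positive vector $y$, we have $X_j\cap\Ga y=\emptyset$ for $j$ large
enough. Since $V$ is countable, a property holds for almost every $r$-frame as
soon as it holds for at least one term of every generic sequence.

The first lemma is the classical case of Theorem \ref{theo:main}.

\begin{lemm}\label{lem:eichler}
Let $K$ be a compact open subgroup of $G(\Af)$ and let $\La=G(k)\cap K$. Then
$V^r\cap Kx=\La x$ for every $r$-frame $x$.
\end{lemm}

\dem Let $\kappa\in K$ with $\kappa x\in V^r$. By Witt's theorem, an element of
$\SO(V)(k)$ maps $x$ to $\kappa x$. The groups $\SO(V)(k)$ and
$\SO(X^\perp)(k)$ have the same spinor norms \cite[101:8]{OMe}, hence
$\kappa x=gx$ for some $g\in G(k)$. By strong approximation for
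$\Spin(X^\perp)$, we have $g^{-1}\kappa\in hK$ for some $h\in G(k)$ fixing $x$.
Then $gh\in\La$ and $ghx=\kappa x$. \cqfd

A {\it level} is a compact open subgroup $K=\prod_\p K_\p$ of $G(\Af)$ such
that $\La=G(k)\cap K$ is torsion free. Given a level, we fix a lattice $L$ in
$V$ over the ring of integers of $k$, and a finite set $S$ of finite places,
containing the dyadic ones, such that for $\p\notin S$ the lattice $L_\p$ is
unimodular and $K_\p$ is its stabilizer in $G(k_\p)$. In the next two lemmas,
the subspace $X$ may be degenerate.

\begin{lemm}\label{lem:good}
Let $\p\notin S$ and let $X$ be a subspace of dimension $r$ of $V_\p$. Let
$U\subset V_\p$ be either a line, or a plane containing a vector of $L_\p$ on
which $q$ is a unit. Then $\kappa X\perp U$ for some $\kappa\in K_\p$.
\end{lemm}

\dem The reduction modulo $\p$ of $L_\p\cap U^\perp$ is the orthogonal of the
reduction of $L_\p\cap U$. Its dimension is at least $n-1$ and its radical has
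dimension at most $1$, so its rank is at least $n-2\geq 2r+1$. By Hensel's
lemma, $L_\p\cap U^\perp$ contains an orthogonal sum $H$ of $r$ hyperbolic
planes, with isotropic bases $(e_i,f_i)$ such that $\langle e_i,f_i\rangle=1$.
If $(x_1,\dots,x_r)$ is a basis of $X\cap L_\p$, then the vectors
$$
x'_i=e_i+\frac12\sum_{l=1}^r\langle x_i,x_l\rangle f_l
$$
have the same Gram matrix, and span a direct summand of $L_\p$. By Witt's
theorem over local rings \cite[\S 4]{Kne2}, an isometry of $L_\p$ maps each
$x_i$ to $x'_i$. The orthogonal of $H$ in $L_\p$ is unimodular of rank at least
$2$, hence represents all the units. Composing with reflections in its vectors,
we may make the determinant and the spinor norm trivial \cite[92:5]{OMe}. The
isometry then lifts to $K_\p$. \cqfd

\begin{lemm}\label{lem:open}
Let $\p$ be any finite place, and let $U,X$ be orthogonal subspaces of $V_\p$,
with $U$ nondegenerate. If $U'$ and $X'$ are close enough to $U$ and $X$ in
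their Grassmannians, then $\kappa X'\perp U'$ for some $\kappa\in K_\p$.
\end{lemm}

\dem Let $(x_i)$ and $(u_l)$ be bases of $X$ and $U$. The map
$g\mapsto(\langle gx_i,u_l\rangle)_{i,l}$ on $K_\p$ vanishes at $g=1$. For
$y\in V_\p$ and $u\in U$, its derivative at $1$ in the direction
$z\mapsto\langle y,z\rangle u-\langle u,z\rangle y$ is the matrix
$(\langle y,x_i\rangle\langle u,u_l\rangle)_{i,l}$. These matrices span the
space of all matrices, so the map is a submersion at $1$. The result follows
from the implicit function theorem, with the two bases as parameters. \cqfd

\section{Using adelic periods to find closed geodesics}
\label{sect:periods}

We fix a level $K$, with $\La$, $L$ and $S$ as above. We will use the following
particular case of the main theorem of \cite[\S 1.3]{GO}.

\begin{theo}[Gorodnik-Oh]\label{theo:GO}
Let $G'$ be an anisotropic simply connected semisimple $k$-group, let $K'$ be a
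compact open subgroup of $G'(\Af)$, and let $g_j\in G'(\Ad)$. Let $H_j$ be
simply connected semisimple $k$-subgroups of $G'$. Assume that there is a place
$v$ such that all the almost $k_v$-simple factors of all the $H_j$ are
isotropic. Then, after passing to a subsequence, there exist a connected
$k$-subgroup $H$ of $G'$ and elements $\delta_j\in G'(k)$, $h_j\in H_j(\Ad)$
such that

(i) $\delta_jH_j\delta_j^{-1}\subset H$ for every $j$, and $\delta_jh_jg_j$
converges in $G'(\Ad)$;

(ii) if $H=G'$, the homogeneous probability measures on
$G'(k)\bs G'(k)H_j(\Ad)g_j$ converge, on the continuous $K'$-invariant
functions, to the invariant probability measure on $G'(k)\bs G'(\Ad)$.
\end{theo}

\begin{prop}\label{prop:rep}
Let $P\subset V$ be a nondegenerate plane which is not positive, and let
$(x_j)$ be a generic sequence of $r$-frames. Assume that for every $j$, there
exists $\kappa_j\in K$ such that $\kappa_jx_j$ is orthogonal to $P$. Then for
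$j$ large enough, $\La x_j$ contains a frame orthogonal to $P$.
\end{prop}

\dem It suffices to prove the result along some subsequence of any given
subsequence. The space $W=P^\perp$ is positive, of dimension $n-1\geq 2r+2$.
Let $G'=\Spin(W)$ and $K'=K\cap G'(\Af)$. By the Hasse-Minkowski theorem, $W$
contains a frame $z_j$ with the same Gram matrix as $x_j$. Let $U_j$ be its
orthogonal in $W$ and let $H_j=\Spin(U_j)$. Note that
\begin{equation}\label{eq:dim}
\dim U_j\geq 3\;\;\;{\rm and}\;\;\;\dim U_j>\tfrac12\dim W\;.
\end{equation}
At every finite place, the spinor norm of $\SO(U_j)$ is onto. By Witt's
theorem, used in its integral form at almost all places as in Lemma
\ref{lem:good}, there hence exists $g_j\in G'(\Af)$ such that
\begin{equation}\label{eq:gj}
g_j^{-1}z_j=\kappa_jx_j\;.
\end{equation}
Choose a finite place $v$ at which $W$ has Witt index
$\lfloor\frac{n-1}{2}\rfloor\geq r+1$. Every $U_j$ is isotropic at $v$, hence
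so is every almost $k_v$-simple factor of $H_j$. (If $\dim U_j=4$, then $H_j$
is quasi-split at $v$.) We apply Theorem \ref{theo:GO} and distinguish two
cases.

Suppose that $H=G'$. For $j$ large enough, $H_j(\Ad)g_j$ meets the open and
closed set $G'(k)G'(k\otimes_\QQ\RR)K'$. So $hg_j=\delta\kappa$ in $G'(\Af)$
for some $h\in H_j(\Af)$, $\delta\in G'(k)$ and $\kappa\in K'$. By Equation
\eqref{eq:gj}, the frame $\delta^{-1}z_j\in W^r$ is equal to
$\kappa\kappa_jx_j$. It belongs to $\La x_j$ by Lemma \ref{lem:eichler}, as
required.

Suppose that $H\neq G'$. If two subspaces $U',U''$ of $W$ contain a common
vector $e\neq 0$, then $\mathfrak{so}(U')$ and $\mathfrak{so}(U'')$ generate
the Lie algebra $\mathfrak{so}(U'+U'')$. Indeed, their sum contains
$e\wedge(U'+U'')$, and $[e\wedge a,e\wedge b]$ is a nonzero multiple of
$a\wedge b$ if $a,b\perp e$. By \eqref{eq:dim}, the Lie algebra of $H$ thus
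contains $\mathfrak{so}(\sum_j\delta_jU_j)$. Hence some nonzero $y\in W$ is
orthogonal to every $\delta_jU_j$. Write $y$ as a linear combination of the
vectors of $\delta_jz_j$, and let $y_j\in X_j$ be the same linear combination
of the vectors of $x_j$. By Equation \eqref{eq:gj}, we have at the finite
places
$$
\kappa_jy_j=(\delta_jh_jg_j)^{-1}y\;.
$$
As $\delta_jh_jg_j$ converges, the vectors $y_j$ lie in a single $K$-orbit for
$j$ large enough. By Lemma \ref{lem:eichler}, they lie in a single $\La$-orbit.
This contradicts the genericity of $(x_j)$. \cqfd

For $u\in V$ with $q(u)\neq0$, let $s_u$ be the reflection of $V$ which fixes
$u^\perp$. The conjugation by $s_u$ lifts to an involutive $k$-automorphism of
$G$, which we call a {\it reflection} of $G$.

\begin{prop}\label{prop:axes}
Let $w\notin S$ be a finite place and let $(x_j)$ be a generic sequence of
$r$-frames. After passing to a subsequence, there exists a reflection $\sigma$
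of $G$ such that

(i) the groups $K_w$ and $\sigma(K_w)$ generate $G(k_w)$;

(ii) every neighbourhood of $1$ in $G(\Af)$ contains a nonempty open set
$\Omega$ with the following property: for every $\ga\in G(k)\cap\Omega$, the
element $\sigma(\ga)\ga^{-1}$ belongs to $\La$, and it fixes a frame of
$\La x_j$ for every large enough $j$.
\end{prop}

\dem By a diagonal extraction, we may assume that for every $\p$, the subspaces
$X_j\otimes k_\p$ converge to a subspace $X_\p$ of $V_\p$.

For $\p\in S$, choose a nonisotropic vector $u_\p\in X_\p^\perp$, which exists
since $\dim X_\p^\perp>\frac{n+1}{2}$. Choose $u_w\in L_w$ such that $q(u_w)$
has valuation $1$. Let $u\in V$ be close to $u_\p$ for all $\p\in S\cup\{w\}$,
and let $\sigma$ be the reflection defined by $u$. By Lemma \ref{lem:open} for
$\p\in S$ and Lemma \ref{lem:good} for $\p\notin S$, there exists for every
$\p$ an element $\kappa_\p\in K_\p$ with $\kappa_\p X_\p\perp u$.

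(i) The vector $u$ is primitive in $L_w$ and $q(u)$ is not a unit, so
$s_uL_w\neq L_w$. As $K_w$ is irreducible on the reduction of $L_w$, it
preserves no other unimodular lattice. Hence $\sigma(K_w)\neq K_w$. Being
maximal parahoric subgroups of the simply connected group $G(k_w)$, these two
groups are maximal subgroups, and they generate it.

(ii) The given neighbourhood contains an open subgroup
$K''=\prod_\p K''_\p$ of $K\cap\sigma(K)$. Let $T\supset S$ be a finite set of
finite places outside which $u\in L_\p$ and $q(u)$ is a unit. Let $\p\in T$.
The orthogonal of $\kappa_\p X_\p$ in $u^\perp$ has dimension $n-r>\frac n2$,
so it contains a nonisotropic vector. With $u$, this vector spans a
nondegenerate plane $P_\p$ orthogonal to $\kappa_\p X_\p$. Choose
$t_\p\in K''_\p\cap\Spin(P_\p)$ such that $u$ and $t_\p u$ span $P_\p$. Let
$\Omega$ be the set of elements of $K''$ whose component at each $\p\in T$ lies
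in a small enough open neighbourhood of $t_\p$.

Let $\ga\in G(k)\cap\Omega$ and let $P$ be the span of $u$ and $\ga u$. It is
close to $P_\p$ for $\p\in T$, hence is a nondegenerate plane. The element
$\sigma(\ga)\ga^{-1}$ lies in $\La$ and acts on $V$ as $s_us_{\ga u}$. It is
therefore nontrivial and fixes $P^\perp$ pointwise. Since $\La$ is torsion
free, $\La\cap\Spin(P)$ is infinite, so $P$ is not positive. By Lemma
\ref{lem:open} for $\p\in T$ and Lemma \ref{lem:good} for $\p\notin T$, the
hypothesis of Proposition \ref{prop:rep} holds for all large $j$. Hence
$\La x_j$ eventually contains a frame in $P^\perp$. \cqfd

\section{The action of a reflection on the congruence kernel}
\label{sect:kernel}

We keep the level $K$. Let $\wh G$ be the completion of $G(k)$ for the topology
defined by its arithmetic subgroups. There is an exact sequence of locally
compact groups
$$
1\longrightarrow C\longrightarrow\wh G\longrightarrow G(\Af)\longrightarrow 1\;,
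$$
where the projection is open and the {\it congruence kernel} $C$ is profinite
(see \cite[\S 2]{PR2}). The preimage of $K$ is the profinite completion
$\wh\La$ of $\La$, and $G(k)\cap\wh\La=\La$. Every reflection of $G$ acts on
this sequence.

Fix a finite place $w\notin S$ at which $V$ has Witt index
$\lfloor\frac{n+1}{2}\rfloor\geq r+2$. Then $G$ is split over $k_w$, and
$G(k_w)$ is perfect and has no proper subgroup of finite index. Let
$K^w=\prod_{\p\neq w}K_\p$ and $\La^w=G(k)\cap(K^w\times G(k_w))$. We need two
known results.

\begin{theo}\label{theo:csp}
(i) The natural map $\La^w\to K^w$ identifies $K^w$ with the profinite
completion of $\La^w$.

(ii) If a topological central extension of $G(k_w)$ by $\RR/\ZZ$ splits
continuously over the subgroup $\SL_2(k_w)$ attached to a long root, then it
splits continuously.
\end{theo}

Assertion (i) is the congruence subgroup property for $\La^w$. The centrality
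of the congruence kernel is due to Kneser \cite{Kne1} in at least $8$
variables, and to Rapinchuk and Tomanov in at least $5$ variables; see
\cite[\S 5]{PR2}. Its triviality then follows from \cite[Theo.~2 and 3]{PR2},
since $G$ is isotropic at $w$. Assertion (ii) is due to Moore \cite{Moo}; see
also \cite[\S 1]{PR1}.

\medskip
Let $\Ga$ be a normal subgroup of finite index of $\La$ with $\ov\Ga=K$. Let
$F=\La/\Ga$ and let $\pi:\wh\La\to F$ be the projection. Since $\ker\pi$ maps
onto $K$, we have $\pi(C)=F$. Let $C_0=C\cap\ker\pi$.

\begin{prop}\label{prop:kernel}
Let $\sigma$ be a reflection of $G$ such that $K_w$ and $\sigma(K_w)$ generate
$G(k_w)$. Then $F_0=\pi(\sigma(C_0))$ is a normal subgroup of $F$, and
$F=F_0\,\pi(\La_x)$ for every $r$-frame $x$.
\end{prop}

\dem The group $\sigma(C_0)$ is normal in $C$, so $F_0$ is normal in $F$. Let
$F_1=F/F_0$ and let $\pi_1:\wh\La\to F_1$ be the projection. The group
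$$
C_1=C\cap\ker\pi_1=C_0\,\sigma(C_0)
$$
is normalized by $\wh\La$ and invariant under $\sigma$. Hence it is also
normalized by $\sigma(\wh\La)$, and therefore by the whole preimage of
$K^w\times G(k_w)$ in $\wh G$. Dividing this preimage by $C_1$, we get an
extension
$$
1\longrightarrow F_1\longrightarrow E\longrightarrow
K^w\times G(k_w)\longrightarrow 1\;,
$$
in which the image of $\La^w$ is dense. Let $E_w\subset E$ be the preimage of
$G(k_w)$.

Let us prove that $F_1$ is central in $E$ and that $E_w$ has no nontrivial
continuous character. Let $Z$ be the centralizer of $F_1$ in $E_w$, which has
finite index, and let $D$ be the closure of $[Z,Z]$. Both $Z$ and $D$ are
normal in $E$ and map onto $G(k_w)$. Thus $E/D$ is a profinite group, an
extension of $K^w$ by $F_1/(F_1\cap D)$. By Theorem \ref{theo:csp} (i), the map
$\La^w\to E/D$ extends to a continuous morphism $K^w\to E/D$. By density, this
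morphism is onto and is a section of the projection. Hence $F_1\subset D$, and
$D=Z=E_w$. So $E_w$ is topologically perfect and centralizes $F_1$, which is in
particular abelian. As $\wh\La$ acts on $F_1$ by inner automorphisms, and $E$
is generated by $E_w$ and $\wh\La/C_1$, the group $F_1$ is central in $E$.

Now let $B=\pi_1(\La_x)\subset F_1$ and $H=\Spin(X^\perp)$. Let $\widetilde H$
be the closure of the image of $\La^w\cap H(k)$ in $E/B$. The projection from
$E/B$ to $K^w\times G(k_w)$ is proper, so by strong approximation the image of
$\widetilde H$ contains $H(k_w)$.

We claim that $\widetilde H$ meets $F_1/B$ trivially. An element of the
intersection lies in the open subgroup $(\wh\La/C_1)/B$, hence is a limit of
images of elements of $\La_x$. On this open subgroup, $\pi_1$ induces a
continuous morphism to $F_1/B$, which is trivial on $\La_x$ and is the identity
on $F_1/B$. This proves the claim.

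Consequently, the central extension $E_w/B$ of $G(k_w)$ splits continuously
over $H(k_w)$. The Witt index of $X^\perp$ at $w$ is at least $2$. So $H(k_w)$
contains the spin group of a sum of two hyperbolic planes, which is a product
of two long root subgroups $\SL_2(k_w)$ of $G(k_w)$. By Theorem \ref{theo:csp}
(ii), every character of $F_1/B$ extends to a continuous character of $E_w$,
hence is trivial. Therefore $B=F_1$. \cqfd

\section{Classifying frames and binary Hamiltonian forms}
\label{sect:class}

Every arithmetic subgroup $\Ga$ of $G(k)$ has a finite index subgroup which,
for some level $K$, is normal in $\La$ and dense in $K$. Indeed, let $\Ga'$ be
the normal core of $\Ga$ in $G(k)\cap\ov\Ga$, choose a level
$K\subset\ov{\Ga'}$, and take $\Ga'\cap K$. We call such a subgroup {\it
adapted}. For an adapted group, we use the notation $w,F,\pi,C_0$ of Section
\ref{sect:kernel}.

\medskip
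\noindent{\bf Proof of Theorem \ref{theo:main} when $N=\Ga$. }
If $\Ga'$ has finite index in $\Ga$, then $\ov\Ga=\Ga\,\ov{\Ga'}$, so the
result for $\Ga'$ implies the result for $\Ga$. We may hence assume that $\Ga$
is adapted. By Lemma \ref{lem:eichler}, we have to show that $\La x=\Ga x$,
that is $\pi(\La_x)=F$, for almost every $x$.

Let $(x_j)$ be a generic sequence. Pass to a subsequence and choose $\sigma$ as
in Proposition \ref{prop:axes}, and let $F_0=\pi(\sigma(C_0))$. For every
$a\in F_0$, the set
$$
\Theta_a=\{t\in\wh\La\cap\sigma(\wh\La)\;:\;\pi(t)=1,\;\pi(\sigma(t))=a\}
$$
is open and meets $C$. Its image in $G(\Af)$ is thus a neighbourhood of $1$,
and contains a set $\Omega$ as in Proposition \ref{prop:axes} (ii). Since
$G(k)$ is dense in $\wh G$, there exists $\ga\in G(k)\cap\Theta_a$ whose image
lies in $\Omega$. We have $\pi(\sigma(\ga)\ga^{-1})=a$, and for $j$ large
enough a $\La$-conjugate of $\sigma(\ga)\ga^{-1}$ fixes $x_j$.

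Hence for $j$ large enough, the group $B=\pi(\La_{x_j})$ contains an
$F$-conjugate of every element of $F_0$. By Proposition \ref{prop:kernel}, we
have $F=F_0B$. It follows that $F_0$ is the union of the $F_0$-conjugates of
$B\cap F_0$. By Jordan's theorem, a finite group is not the union of the
conjugates of a proper subgroup. So $F_0\subset B$, and $B=F$. \cqfd

The closed geodesics used in this proof do not depend on $j$. This allows us to
treat infinite abelian quotients too.

\begin{prop}\label{prop:index}
Let $\Ga$ be an arithmetic subgroup of $G(k)$ and let $\varphi:\Ga\to\ZZ^b$ be
a morphism. There exists an integer $d\geq 1$ such that
$\varphi(\Ga_x)\supset d\,\varphi(\Ga)$ for almost every $r$-frame $x$.
\end{prop}

\dem We may assume that $\Ga$ is adapted and that $\varphi$ is onto. If the
result fails, there is a generic sequence $(x_j)$ with
$\varphi(\Ga_{x_j})\not\supset j!\,\ZZ^b$ for every $j$. Pass to a subsequence
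and choose $\sigma$ as in Proposition \ref{prop:axes}. On
$\Ga'=\Ga\cap\sigma(\Ga)$, consider the morphism
$$
\psi:\ga\mapsto\varphi(\sigma(\ga)\ga^{-1})=\varphi(\sigma(\ga))-\varphi(\ga)\;.
$$

We claim that $\psi(\Ga')$ has finite index in $\ZZ^b$. Otherwise, some nonzero
$\alpha\in H^1(\Ga,\RR)$ satisfies $\alpha\circ\sigma=\alpha$ on $\Ga'$. Since
$1<\frac{n-1}{2}$, every cohomology class of degree $1$ on a finite volume
hyperbolic $n$-manifold has a unique square integrable harmonic representative
\cite{MP}. Let $\omega$ be the lift to $\hnr$ of the representative of
$\alpha$. By uniqueness on $\Ga'\bs\hnr$, it is invariant under the isometry
which induces $\sigma$, hence under the group generated by $\Ga$ and
$\sigma(\Ga)$. The closure of this group in $G(\Af)$ contains $G(k_w)$, so
$\Ga$ has infinite index in it. Its image in $\SO_0(n,1)$ is therefore not
discrete, and is dense by Borel's density theorem. Thus $\omega$ is
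$\SO_0(n,1)$-invariant, hence zero, a contradiction.

Apply Proposition \ref{prop:axes} (ii) to the neighbourhood $\ov{\Ga'}$ of $1$.
The set $\Ga'\cap\Omega$ contains a coset of a finite index subgroup of $\Ga'$.
By the claim, it contains elements $\ga_1,\dots,\ga_b$ whose images by $\psi$
are linearly independent. For $j$ large enough, each
$\sigma(\ga_i)\ga_i^{-1}$ fixes a frame of $\La x_j$, and $\La x_j=\Ga x_j$ by
the case $N=\Ga$ of Theorem \ref{theo:main}. Hence $\varphi(\Ga_{x_j})$
contains the fixed finite index subgroup generated by the $\psi(\ga_i)$. This
contradicts the choice of $(x_j)$. \cqfd

\noindent{\bf End of the proof of Theorem \ref{theo:main}. }
The group $\Ga/N$ is finitely generated and abelian. By Proposition
\ref{prop:index}, it has a finite index subgroup which is contained in the
image of $\Ga_x$ for almost every $x$. Let $\Ga'\supset N$ be its preimage, so
that $\Ga'\subset N\Ga_x$. By the case already proved, applied to $\Ga'$, we
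have for almost every $x$
$$
V^r\cap\ov Nx\;\subset\;V^r\cap\ov{\Ga'}x\;=\;\Ga'x\;\subset\;Nx\;.\eqno{\Box}
$$

\noindent{\bf Proof of Corollary \ref{coro:covers}. }
Let $\Ga''=G(k)\cap\ov{\Ga'}$. By Theorem \ref{theo:main}, we have
$\Ga''x=\Ga'x$, that is $\Ga''=\Ga'\Ga''_x$, for almost every positive vector
$x$. In case (1), we have $\Ga\subset\Ga''$, hence $\Ga x=\Ga'x$, and the
result follows. In case (2), we have $\Ga''\subset\Ga$, and
$\Ga''_x\subset\Ga'$ for at least one such $x$. Hence $\Ga'=\Ga''$. \cqfd

\noindent{\bf Proof of Theorem \ref{theo:ham}. }
Let $k=\QQ$, let $V$ be the space of binary Hamiltonian forms with $a,c\in\QQ$
and $b\in A$, let $q=\Delta$, and let $L$ be the lattice of integral forms. The
signature of $q$ is $(5,1)$. The action $f\mapsto f\circ g^{-1}$ preserves $q$
\cite[\S 4]{PP}, and identifies the simply connected group $\SL_2(A)$ with
$G(\QQ)$. The positive vectors are the indefinite forms, and the primitive
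forms lying on finitely many $\Ga$-orbits of lines have bounded discriminant.
So the first assertion is the case $n=5$, $r=1$ of Theorem \ref{theo:main}.

Let $\Pi_\Delta$ be the set of vectors of $\prod_pL_p$ which are primitive at
every prime $p$ and have discriminant $\Delta$. By Witt's theorem as in
Equation \eqref{eq:gj}, it lies in the $G(\Af)$-orbit of the form
$\n(u)-\Delta\n(v)$. Since $G(\Af)=\ov\Ga\,G(\QQ)$, every $\ov\Ga$-orbit in
$\Pi_\Delta$ contains a primitive integral form. For $\Delta\geq\Delta_0$, the
number of classes is hence the cardinality of $\ov\Ga\bs\Pi_\Delta$.

For a large enough finite set of primes $S$, we have
$\ov\Ga=K_S\times\prod_{p\notin S}K_p$, with $K_p$ as in Lemma \ref{lem:good}.
The proof of that lemma shows that for $p\notin S$, the primitive vectors of
$L_p$ with discriminant $\Delta$ form exactly one $K_p$-orbit. Let $\Pi$ be the
compact set of vectors of $\prod_{p\in S}L_p$ with primitive components. The
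map $q$ is a submersion on $\Pi$, and the orbit maps of $K_S$ are submersions
to its fibers. So $q$ induces a local homeomorphism
$K_S\bs\Pi\to\prod_{p\in S}\ZZ_p$ between compact Hausdorff spaces. The
cardinality of its fibers is locally constant, hence periodic on $\ZZ$. \cqfd

\noindent{\bf Remarks.}
(1) In Theorem \ref{theo:ham}, let $\Ga''=G(\QQ)\cap\ov\Ga$ be the congruence
closure of $\Ga$. Then $[\Ga''_f:\Ga_f]=[\Ga'':\Ga]$ for every primitive $f$
with $\Delta(f)\geq\Delta_0$. This reduces the covolume of $\Ga_f$, which
occurs in the counting formula of \cite[\S 6]{PP}, to that of a congruence
group.

(2) The exceptions in Theorem \ref{theo:main} cannot be avoided. By \cite{Mil},
there are congruence groups $\La$ and positive vectors $x$ whose hypersurface
is embedded and nonseparating in $\La\bs\hnr$. Let $\Ga$ be the group of the
dual cyclic cover of prime degree $\ell$. If $\ell$ is large, then
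$\ov\Ga=\ov\La$, since $\ov\La$ has finite abelianization. But $\Ga$ contains
$\La_x$, so $\La x$ splits into $\ell$ orbits of $\Ga$.

\section{Totally geodesic cycles in cyclic covers}
\label{sect:cycles}

We first extend Proposition \ref{prop:index} to all positive subspaces, the
zero subspace being counted as positive.

\begin{lemm}\label{lem:finite}
Let $\Ga$ be an arithmetic subgroup of $G(k)$ and let $\varphi:\Ga\to\ZZ^b$ be
a morphism. There exist $d\geq 1$ and a finite set $\Z$ of positive subspaces
of dimension at most $r$, such that every positive subspace $X$ of dimension at
most $r$ contains a $\Ga$-translate of some $Z\in\Z$ with
$\varphi(\Ga_X)\supset d\,\varphi(\Ga_Z)$.
\end{lemm}

\dem We argue by induction on $r$, the case $r=0$ being trivial. We only have
to consider the subspaces $X$ of dimension $r$. By Proposition
\ref{prop:index}, we may take $Z=0$ unless a translate of $X$ contains a vector
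$y$ from some finite set. Such a translate is $ky\oplus X'$ with
$X'\subset y^\perp$, and its pointwise stabilizer is $(\Ga_y)_{X'}$. The
induction hypothesis applies to $y^\perp$ and $\Ga_y$, since
$n-1\geq 2(r-1)+3$. \cqfd

Let $M$ be as in Theorem \ref{theo:hodge}. Up to a finite cover, we have
$M=\Ga\bs\hnr$ with $\Ga\subset G(k)$ neat and $V$ anisotropic. By \cite{BHW},
the hyperbolic group $\Ga$ is virtually the fundamental group of a compact
special cube complex, and we may assume that it is one. Its quasiconvex
subgroups, and the products of two of them, are then separable (see
\cite{She}). We will also use the following case of \cite[Theo.~1.6]{She},
which builds on the work of Haglund and Wise.

\begin{theo}[Shepherd]\label{theo:she}
Let $\Xi$ be a quasiconvex subgroup of $\Ga$, and let $g\in\Ga$ have no nonzero
power conjugate into $\Xi$. There exist a finite index normal subgroup $\Ga'$
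of $\Ga$ and a morphism $\Ga'\to\ZZ$ which is nonzero on
$\Ga'\cap\langle g\rangle$ and zero on $\Ga'\cap\ga\,\Xi\,\ga^{-1}$ for every
$\ga\in\Ga$.
\end{theo}

The homology classes of Theorem \ref{theo:hodge} (2) will come from bent
submanifolds, obtained by a classical cut and paste construction (see \cite{HJ}
for recent constructions of nongeodesic hypersurfaces in these manifolds).

\begin{lemm}\label{lem:bent}
After replacing $M$ by a finite cover, there exist closed connected oriented
manifolds $\Sigma$ and $\Sigma^*$, of dimensions $n-r$ and $r$, with maps to
$M$, and a quasiconvex subgroup $\Xi$ of $\Ga$, such that

(i) the intersection number $\Sigma\cdot\Sigma^*$ is nonzero;

(ii) the images of $\pi_1\Sigma$ and $\pi_1\Sigma^*$ are conjugate into $\Xi$;

(iii) for every positive subspace $X$ of dimension at most $r$, some element of
$\Ga_X$ has no nonzero power conjugate into $\Xi$.
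\end{lemm}

\dem Let $s=n-r$. Let $(e_0,\dots,e_n)$ be an orthogonal basis of $V$ with
$e_1,\dots,e_n$ positive. Let $Y_1,Y_2,Y_3$ be the oriented totally geodesic
subspaces of $\hnr$ defined by the spans of
$$
(e_0,\dots,e_s)\;,\;\;\;(e_0,\dots,e_{s-1},e_{s+1})\;,\;\;\;
(e_0,e_{s+1},\dots,e_n)\;.
$$
Then $Y_1$ and $Y_2$ meet orthogonally along a common hyperplane $Y_0$, and
$Y_3$ meets $Y_1$ transversally in a point. Let $\Ga_i$ be the stabilizer of
$Y_i$. The manifolds $\Sigma_i=\Ga_i\bs Y_i$ are closed and oriented. Let
$\Sigma^*=\Sigma_3$.

The elements $\ga\in\Ga$ such that $\ga Y_1$ meets $Y_3$ form finitely many
double cosets $\Ga_3\ga\Ga_1$. By separability, some finite index normal
subgroup of $\Ga$ meets only the trivial one. In the corresponding cover, all
the intersection points of $\Sigma_1$ and $\Sigma^*$ are transverse and have
the same sign. We may hence assume, as in \cite{BHW}, that
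$\Sigma_1\cdot\Sigma^*\neq 0$.

Let $R$ be large. Since $\Ga_0$ is separable, there are finite covers
$\Sigma'_1,\Sigma'_2$ of $\Sigma_1,\Sigma_2$ in which $\Sigma_0$ embeds with a
collar of width $R$. Cut both of them along $\Sigma_0$, and reglue each side in
$\Sigma'_1$ to a side in $\Sigma'_2$, respecting the orientations. We get a
closed hyperbolic $s$-manifold with a map to $M$, representing
$[\Sigma'_1]+[\Sigma'_2]$. For one of the two orientations of $Y_2$, its
intersection number with $\Sigma^*$ is nonzero. Hence one of its components
$\Sigma$ satisfies (i).

The lift ${\mathbb H}^s_\RR\to\hnr$ of the map $\Sigma\to M$ is piecewise
isometric, and bent at right angles along hyperplanes at distance at least $2R$
from each other. It maps geodesics to broken geodesics with angles at least
$\frac\pi2$ and inner segments of length at least $2R$. For $R$ large enough,
it is thus a quasi-isometric embedding. The image $\Xi_1$ of $\pi_1\Sigma$ is
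then quasiconvex, and its limit set is a topological $(s-1)$-sphere. Up to
translation, this limit set contains the boundaries of two distinct hyperplanes
of $Y_1$ and of two distinct hyperplanes of $Y_2$, so it is not round. By
invariance of domain, it contains no round $(s-1)$-sphere. Neither does the
limit set of $\Ga_3$, since $r<s$.

Both groups have a nonempty domain of discontinuity. By Klein's combination
theorem, $\Xi_1$ and a suitable conjugate of $\Ga_3$ generate a quasiconvex
subgroup $\Xi$ of $\Ga$, which is their free product. It satisfies (ii). The
components of its limit set $\partial\Xi$ are points or translates of the limit
sets of the factors. Hence $\partial\Xi$ contains no round $(s-1)$-sphere.

In order to prove (iii), we may assume that $\dim X=r$. Suppose that every
element of $\Ga_X$ has a nonzero power conjugate into $\Xi$. The convex hulls
of the translates of $\partial\Xi$ form a locally finite family. So the
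geodesics with both endpoints in a single translate form a closed set. This set
contains the axes of the elements of $\Ga_X$, hence all the geodesics of
$\C(X)$. By Baire's theorem, some translate $\ga\,\partial\Xi$ contains a
nonempty open subset of the round $(s-1)$-sphere $\partial\C(X)$. Let
$h\in\Ga_X$ have its repelling fixed point in this open subset. The convex
hulls of the sets $h^i\ga\,\partial\Xi$ for $i\geq 0$ meet a fixed compact set,
so infinitely many of these sets coincide. That set contains $\partial\C(X)$, a
contradiction. \cqfd

\noindent{\bf Proof of Theorem \ref{theo:hodge}. }
Let $\Sigma,\Sigma^*,\Xi$ be as in Lemma \ref{lem:bent}. For a finite index
normal subgroup $\Ga'$ of $\Ga$, let $U(\Ga')$ be the group of morphisms
$\Ga'\to\ZZ$ which vanish on $\Ga'\cap\ga\,\Xi\,\ga^{-1}$ for every
$\ga\in\Ga$. Say that a positive subspace $X$ of dimension at most $r$ is {\it
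bad} for $\Ga'$ if every element of $U(\Ga')$ vanishes on $\Ga'_X$. The set of
bad subspaces is $\Ga$-invariant, and it can only decrease when $\Ga'$
decreases.

Apply Lemma \ref{lem:finite} to the morphism $\Ga'\to\ZZ^b$ defined by a basis
of $U(\Ga')$. Every bad subspace contains a bad translate of an element of
$\Z$. Hence the bad subspaces of smallest dimension form finitely many
$\Ga$-orbits. By Lemma \ref{lem:bent} (iii) and Theorem \ref{theo:she}, none of
them is bad for some smaller $\Ga'$. After at most $r+1$ such steps, we obtain
a group $\Ga'$ with no bad subspace.

Let $\Z$ be the finite set given by Lemma \ref{lem:finite} for this group. For
each $Z\in\Z$, the elements of $U(\Ga')$ which vanish on $\Ga'_Z$ form a
subgroup of infinite index. So some $\varphi\in U(\Ga')$ vanishes on none of
these groups. By Lemma \ref{lem:finite}, there then exists $e\geq 1$ such that
$\varphi(\Ga'_X)\supset e\ZZ$ for every positive subspace $X$ of dimension $r$.
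Define
$$
M_m=\varphi^{-1}(me\ZZ)\bs\hnr\;.
$$
The morphism $\varphi/e:\pi_1M_1\to\ZZ$ is onto when restricted to the
stabilizer of any such $X$. This proves (1). It also shows that the class of
every closed totally geodesic submanifold of codimension $r$ of $M_m$ is the
transfer of a class of $M_1$. The span of these classes hence has dimension at
most $\dim H_{n-r}(M_1,\QQ)$.

The pull-backs of $\Sigma$ and $\Sigma^*$ to $M_1$ have a nonzero intersection
number, hence so do two of their components $\Sigma'$ and $\Sigma''$. By Lemma
\ref{lem:bent} (ii), the morphism $\varphi$ vanishes on their fundamental
groups, so they lift to the infinite cyclic cover of $M_1$. Let $a_i$ be the
intersection number of a lift of $\Sigma'$ with the $i$-th translate of a lift
of $\Sigma''$. The Laurent polynomial $Q(t)=\sum_ia_it^i$ is nonzero, since
$Q(1)=\Sigma'\cdot\Sigma''$. In $M_m$, the intersection matrix of the $m$ lifts
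of $\Sigma'$ with the $m$ lifts of $\Sigma''$ is circulant, with eigenvalues
$Q(\zeta)$ for $\zeta^m=1$. Its rank is at least $m$ minus the number of
nonzero roots of $Q$. This rank is a lower bound for
$\dim H_{n-r}(M_m,\QQ)$, which proves (2). \cqfd

\end{document}
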